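\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm,a4paper]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\Res}{\mathop{\mathrm{Res}}}
\newcommand{\om}{\omega}
\newcommand{\hom@}{}
\newcommand{\oh}{\widehat{\omega}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\sch}{\mathsf s}
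\newcommand{\sQ}{\mathsf Q}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\ii}{\mathrm i}

\title{\bf Logarithmic Topological Recursion at Arbitrary Residues:\\ Vertex Formula and Mirror Curves of Calabi--Yau Fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}: Logarithmic topological recursion accepts differentials $dx$ and $dy$ with arbitrary complex residues, while mirror curves of toric Calabi--Yau threefolds only supply integral ones. Hock, Marchal and Orantin defined free energies in this generality. They found refined structures in two unramified examples and suggested that Calabi--Yau fivefolds might explain them.

We solve the recursion for differentials with simple poles near a maximal degeneration of the curve, in any genus. The correlators and free energies are given by a sum over partitions of products of topological vertices, with a different quantum parameter at each vertex. We deduce an all-genus mirror theorem for Calabi--Yau manifolds of any odd dimension with a locally anti-diagonal torus action. The mirrors are curves, but in general they do not lie in $\C^*\times\C^*$, and they carry a Prym kernel. For the fivefold $\mathcal O(-1)^{\oplus3}\to\PP^2$ we give the mirror in closed form.

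\tableofcontents

\section{Introduction}
\subsection{From mirror curves to curves with arbitrary residues}

Topological recursion (TR) \cite{EO07} turns a spectral curve $(\Sigma,x,y,B)$ into multidifferentials $\om_{h,n}$ and free energies $F_h$. For the mirror curve of a toric Calabi--Yau threefold, these are generating series of Gromov--Witten invariants. This is the remodeling conjecture \cite{BKMP}, proved in \cite{EO15,FLZ} and recently extended to several branes \cite{FLYZ} and to a family of non-toric threefolds \cite{FL}. On a mirror curve, $dx$ and $dy$ have simple poles, and up to framing their residues and periods are integral. The recursion itself makes no use of this integrality. Its logarithmic version (LogTR) \cite{Hock,ABDKS} also allows poles of $dy$ at which $dx$ is regular, and Hock, Marchal and Orantin \cite{HMO} have defined its free energies.

They computed these free energies for two rational curves without ramification points, keeping the residues arbitrary. The answers contain several quantum parameters at once, as in the refined topological string, and they suggested that Calabi--Yau fivefolds could be the reason. This leaves two questions. What does the recursion compute for arbitrary residues, once the curve has ramification points and handles? And is there a geometry whose invariants these are? We obtain the following answers.

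\begin{itemize}
\item \textbf{A vertex formula} (Theorem~\ref{thm:vertex}). Cut the curve into pairs of pants $v$. Let $m_v$ be the determinant formed by the residues of $dx$ and $dy$ at two ends of $v$. In suitable coordinates $Q_e$ attached to the necks, the free energies are, up to constants, the coefficients $\cF_h$ in
\begin{equation}\label{eq:intro}
\exp\sum_{h\ge0}\hbar^{2h-2}\cF_h=\sum_{\lambda}\prod_{e=(v,\bar v)}(-Q_e)^{|\lambda_e|}\,e^{-\frac{\hbar\,n_e\kappa(\lambda_e)}{2m_vm_{\bar v}}}\prod_v C_{\lambda_1\lambda_2\lambda_3}\big(e^{-\hbar/m_v}\big).
\end{equation}
Here $C$ is the topological vertex and $n_e$ is another determinant of residues. No integrality is assumed. The theorem covers all correlators and allows LogTR-vital singularities, where it produces exactly the free energies of \cite{HMO}.

\item \textbf{A mirror theorem in dimension five and higher} (Theorem~\ref{thm:mirror}). Let $Z$ be a Calabi--Yau manifold of dimension $2k+3$ with a locally anti-diagonal torus action. We construct a spectral curve whose free energies are the equivariant Gromov--Witten potentials of $Z$ in all genera. Two features absent for toric threefolds appear: $y$ has monodromy $y\mapsto\pm y+cx+c'$, and $B$ is twisted by a sign local system.

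\item \textbf{Explicit mirrors}. The second example of \cite{HMO}, with $M$ arbitrary residues, is the Gromov--Witten potential of a toric Calabi--Yau manifold of dimension $2M+1$ (Example~\ref{ex:ZM}). The mirror of the fivefold $\mathcal O(-1)^{\oplus3}\to\PP^2$ is the cubic curve that is mirror to local $\PP^2$, with a Prym kernel and an algebraic mirror map (Theorem~\ref{thm:P2}).
\end{itemize}

The closest earlier work is the following. Eynard and Orantin \cite{EO15} proved the remodeling conjecture by matching two sums over graphs, starting from Eynard's formula \cite{Ey} for a pair of pants. We start from the same formula. We replace the matching by a uniqueness statement for loop equations, in the spirit of \cite{BEO}, which is insensitive to integrality, to vital singularities and to the twist. The idea of sewing states of a chiral boson along necks comes from \cite{AKMV,ADKMV}. Strip geometries were treated with LogTR in \cite{BHM}, and recursions twisted by an involution appear in \cite{GKL,FL}.

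On the Gromov--Witten side, fivefolds were proposed as the setting of the refined string in \cite{BS}. Schuler \cite{Sch} showed that Mumford's relation reduces locally anti-diagonal fivefolds to topological vertices with vertex-dependent parameters, and he noted that this extends to all odd dimensions. Appendix~\ref{app:loc} recovers his formula in the normalization we need. What is new here is the spectral curve. For toric threefolds we claim nothing new.

We do not treat poles of higher order, nor general torus actions. In particular, we do not obtain the refined string on a threefold with a compact divisor.

\subsection{Structure of the article}
Section~\ref{sec:logtr} defines LogTR on twisted curves. Section~\ref{sec:graphs} attaches a family of spectral curves and a mirror map to a trivalent graph. Section~\ref{sec:vertex} states the vertex formula, and Section~\ref{sec:mirror} the mirror theorems. Both end with examples. The longer proofs are in Appendices~\ref{app:corr}--\ref{app:P2}.

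\subsection{Notations and reminders}
\begin{itemize}
\item $\mathcal S(u)=2\sinh(u/2)/u$ and $1/\mathcal S(u)=\sum_{h\ge0}\beta_{2h}u^{2h}$.
\item A partition $\lambda$ has transpose $\lambda^t$, and $\kappa(\lambda)=\sum_i\lambda_i(\lambda_i-2i+1)$. Schur functions $\sch_\lambda(p)$ are polynomials in power sums $p_1,p_2,\dots$. The argument $q^{\nu+\rho}$ means $p_d=\sum_{i\ge1}q^{d(\nu_i-i+1/2)}$, summed to a rational function of $q^{1/2}$.
\item The topological vertex \cite{AKMV}, which is cyclically symmetric, is
\[
C_{\lambda\mu\nu}(q)=q^{\kappa(\lambda)/2}\,\sch_\nu(q^\rho)\sum_\tau \sch_{\lambda^t/\tau}(q^{\nu+\rho})\,\sch_{\mu/\tau}(q^{\nu^t+\rho}).
\]
\item On $\overline{\mathcal M}_{h,n}$ we put $\Lambda(u)=\sum_i(-1)^ic_i(\mathbb E)u^{h-i}$. Mumford's relation is $\Lambda(u)\Lambda(-u)=(-u^2)^h$. For $r_1+r_2+r_3=0$ we set
\[
H_{h,n}(u_1,\dots,u_n)=(r_1r_2r_3)^{n-1}\int_{\overline{\mathcal M}_{h,n}}\frac{\Lambda(r_1)\Lambda(r_2)\Lambda(r_3)}{\prod_i(u_i-\psi_i)}.
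\]
As usual, the integral means $u_1$ for $(h,n)=(0,1)$ and $1/(u_1+u_2)$ for $(h,n)=(0,2)$.
\end{itemize}

\section{LogTR on twisted curves and its known properties}\label{sec:logtr}
\subsection{Definition of the recursion}

\begin{definition}[Twisted spectral curve]\label{def:curve}
A twisted spectral curve consists of:
\begin{itemize}
\item a compact Riemann surface $\Sigma$ with a local system $\LL$ of holonomy $\pm1$;
\item a differential $dx$ with at most simple poles and with simple zeros, called ramification points;
\item a multivalued function $y$ whose branches are related by $y\mapsto\pm y+cx+c'$, the sign being the holonomy of $\LL$, such that $dy$ has at most simple poles and is regular and non-zero at the ramification points;
\item a symmetric $\LL\boxtimes\LL$-valued bidifferential $B$ whose only pole is a double pole of biresidue $1$ on the diagonal.
\end{itemize}
A pole $a$ of $dy$ at which $dx$ is regular is called \emph{vital}. Its residue is denoted by $y_a$.
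\end{definition}

\begin{definition}[Correlators and free energies \cite{ABDKS,HMO}]
Let $\sigma$ be the local involution at a ramification point $o$. Put $\om_{0,1}=y\,dx$, $\om_{0,2}=B$ and, for $2h-2+n>0$ and $I=(z_2,\dots,z_n)$,
\begin{multline}\label{eq:TR}
\om_{h,n}(z_1,I)=\sum_o\Res_{z\to o}\frac{\frac12\int_z^{\sigma z}B(z_1,\cdot)}{\om_{0,1}(\sigma z)-\om_{0,1}(z)}\Big(\om_{h-1,n+1}(z,\sigma z,I)+\sideset{}{'}\sum\om_{h_1}(z,I_1)\,\om_{h_2}(\sigma z,I_2)\Big)\\
+\delta_{n,1}\sum_a\Res_{z\to a}\Big(\int_a^zB(z_1,\cdot)\Big)\,\beta_{2h}\,y_a^{1-2h}\,\partial_x^{2h}\log\big(x-x(a)\big)\,dx .
\end{multline}
The primed sum runs over $h_1+h_2=h$ and $I_1\sqcup I_2=I$, and omits $\om_{0,1}$. With $\Phi$ a local primitive of $\om_{0,1}$, the free energies for $h\ge2$ are defined by
\begin{equation}\label{eq:F}
(2-2h)F_h=\sum_o\Res_o\Phi\,\om_{h,1}-\sum_a\Res_a\big(x-x(a)\big)\Big(\frac12\sum_{h'=1}^{h-1}\frac{\om_{h',1}\,\om_{h-h',1}}{dx}-dy\int\om_{h,1}\Big).
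\end{equation}
\end{definition}

Formula \eqref{eq:TR} sees $y$ only through $y(z)-y(\sigma z)$ and $y_a$. It therefore defines $\LL^{\boxtimes n}$-valued forms.

\begin{remark}[Sign of the vital term]
In \eqref{eq:TR} the vital term has the same sign as $\om_{0,1}$. This is the convention of \cite{ABDKS}, where both carry a minus sign. Definition 2.4 of \cite{HMO} displays the opposite relative sign. The sign used here is the one that returns the free energies $F_{h\ge2}$ of \cite[Example 3.2]{HMO}; see Example~\ref{ex:chain}.
\end{remark}

\subsection{Basic properties}
We use the following facts \cite{EO07,BEO,ABDKS,HMO}. Their proofs are local at the ramification points and vital points, so the twist does not affect them.
\begin{itemize}
\item The stable $\om_{h,n}$ are symmetric and have no residues. Their poles are at ramification points and, for $n=1$, at vital points. At a vital point the principal part of $\om_{h,1}$ is a constant times $(x-x(a))^{-2h}dx$.
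\item \emph{Loop equations.} For all $h\ge0$ and all $I$, the following functions of $z$ are holomorphic at each ramification point:
\begin{equation}\label{eq:loop}
\frac{\om_h(z,I)+\om_h(\sigma z,I)}{dx(z)},\qquad \frac{\om_{h-1}(z,\sigma z,I)+\sum\om_{h_1}(z,I_1)\,\om_{h_2}(\sigma z,I_2)}{dx(z)^2}.
\end{equation}
Here the sum includes $\om_{0,1}$.
\item \emph{Dilaton equation.} If there is no vital point, then for $n\ge1$ and $(h,n)\ne(0,1)$,
\begin{equation}\label{eq:dil}
(2-2h-n)\,\om_{h,n}=\sum_o\Res_{z\to o}\Phi(z)\,\om_{h,n+1}(z,\cdot).
\end{equation}
\end{itemize}
The first loop equation and the form of the vital poles show that \eqref{eq:F} does not depend on the branch of $y$.

\section{Spectral curves attached to a trivalent graph}\label{sec:graphs}

\begin{definition}[Weighted graph]
Let $\Gamma$ be a connected trivalent graph with at least one edge, possibly with legs. A flag (half-edge) is \emph{internal} if it belongs to an edge $e=\{f,\bar f\}$; we write $v,\bar v$ for the vertices of $f,\bar f$. We fix a cyclic order $f,f^+,f^{++}$ at each vertex, together with:
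\begin{itemize}
\item numbers $r_f\in\C$ that sum to zero at each vertex and satisfy $r_{\bar f}=-r_f\ne0$ on edges;
\item a number $m_v\in\C^*$ for each vertex and a sign $\eta_e=\pm1$ for each edge.
\end{itemize}
We put $q_v=e^{-\hbar/m_v}$, and $\varphi_f=r_{f^+}/r_f$ when $r_f\ne0$.
\end{definition}

\subsection{Pairs of pants}
For a vertex $v$, let $P_v\subset\PP^2$ be the line $\sum_{f\in v}U_f=0$, with a puncture $U_f=0$ for each flag. Choose $s_f\in\C$ with $\sum_fs_f=0$ and $r_fs_{f^+}-r_{f^+}s_f=m_v$. These are unique up to adding a multiple of $(r_f)$. Set
\[
x=\sum_{f\in v}r_f\log U_f,\qquad y_v=\sum_{f\in v}s_f\log U_f,
\]
and let $B_v$ be the Bergman kernel of $P_v\cong\PP^1$. If no $r_f$ vanishes, there is one ramification point. Otherwise one leg has $r_f=0$, there is no ramification point, and the puncture of that leg is vital. In both cases we call this point $o_v$. The correlators of $P_v$ are denoted by $\om^v_{h,n}$.

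If $r_f\ne0$, put $z_f=-U_f/U_{f^{++}}$. Near the puncture $f$,
\begin{equation}\label{eq:coord}
X_f=z_f(1-z_f)^{\varphi_f},\qquad dx=r_f\frac{dX_f}{X_f},\qquad y_v=\frac{s_f}{r_f}\,x+\text{const}+\frac{m_v}{r_f}\log(1-z_f).
\end{equation}
The \emph{modes} of a one-form $\alpha$ at $f$ are defined by $\alpha=\sum_d\alpha_{f,d}X_f^{d-1}dX_f$.

Two subtractions are made before taking modes. From $\om_{0,1}$ we remove a term $(cx+c')dx$, so that only modes $d\ne0$ remain. From $\om_{0,2}$, when both arguments are near $f$, we remove $dX_fdX_f'/(X_f-X_f')^2$. We write $\om^\circ_{h,n}$ for the result, and $\om_{h,n}[f_1d_1,\dots,f_nd_n]$ for its joint modes. Finally, define
\begin{equation}\label{eq:Zv}
\cZ_v(p)=\exp\sum_{h\ge0,\,n\ge1}\frac{\hbar^{2h-2+n}}{n!}\sum_{f_i,\ d_i\ge1}\om^v_{h,n}[f_1d_1,\dots,f_nd_n]\prod_{i=1}^n\frac{p_{f_i,d_i}}{d_i}.
\end{equation}

\begin{proposition}[The pair of pants is the topological vertex]\label{prop:pants}
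Put $D_f(d)=\frac1{(d-1)!}\prod_{j=1}^{d-1}(d\varphi_f+j)$. If no $r_f$ vanishes, then
\begin{equation}\label{eq:hodge}
\om^v_{h,n}[f_1d_1,\dots,f_nd_n]=(-1)^{h-1}m_v^{2-2h-n}\prod_{i=1}^n\frac{D_{f_i}(d_i)}{r_{f_i}}\;H_{h,n}\Big(\frac{r_{f_1}}{d_1},\dots,\frac{r_{f_n}}{d_n}\Big).
\end{equation}
In all cases, numbering the flags $1,2,3$ cyclically and taking $\lambda_f=\emptyset$ when $r_f=0$,
\begin{equation}\label{eq:schur}
\cZ_v(p)=\sum_{\lambda_1,\lambda_2,\lambda_3}C_{\lambda_1\lambda_2\lambda_3}(q_v)\prod_f q_v^{\varphi_f\kappa(\lambda_f)/2}\,\sch_{\lambda_f}(p_f).
\end{equation}
\end{proposition}

\begin{proof}
Formula \eqref{eq:hodge} is the known computation of TR on the mirror curve of $\C^3$ \cite{Ey,EO15}. Both sides are rational in the $r_f$, so it holds for complex framings. Given \eqref{eq:hodge}, formula \eqref{eq:schur} is the evaluation of three-partition Hodge integrals \cite{LLLZ,MOOP,NT}. Conventions differ among these references. Ours can be checked on
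\begin{gather*}
\om^v_{0,1}[fd]=-m_vD_f(d)/d,\qquad \om^v_{0,2}[f1,f^+1]=1,\qquad \om^v_{0,2}[f2,f^+1]=2(1+\varphi_f),\\
\om^v_{0,3}[f1,f1,f1]=-\varphi_f^2(1+\varphi_f)^2/m_v,\qquad \om^v_{1,1}[f1]=1/(24m_v).
\end{gather*}

Now let $r_3=0$. Then $\varphi_1=-1$, $\varphi_2=0$ and $X_1X_2=-1$. The vital point is $X_2=1$, with residue $m_v/r_2$. Only $B_v$ and the $\om^v_{h,1}$ are non-zero. With $[d]_v=q_v^{d/2}-q_v^{-d/2}$, formula \eqref{eq:TR} gives
\begin{equation}\label{eq:vitalZ}
\log\cZ_v=\sum_{d\ge1}\frac1d\Big(\frac{(-1)^{d-1}p_{1,d}+p_{2,d}}{[d]_v}+(-1)^{d-1}p_{1,d}\,p_{2,d}\Big).
\end{equation}
The right-hand side of \eqref{eq:schur} is $\sum \sch_{\lambda^t/\tau}(q_v^\rho)\sch_{\mu/\tau}(q_v^\rho)\sch_\lambda(p_1)\sch_\mu(p_2)$. By the Cauchy identities it has the same logarithm.
\end{proof}

\subsection{Plumbing}
Fix $R>0$ so that the discs $|X_f|<2R$ at the internal flags are disjoint coordinate discs, containing neither $o_v$ nor another puncture. For small $t=(t_e)$, let $P_v^t$ be $P_v$ with the discs $|X_f|\le|t_e|/R$ removed. Glue the \emph{necks} $|t_e|/R<|X_f|<R$ by
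\[
X_fX_{\bar f}=t_e .
\]
This gives a compact curve $\Sigma_t$ when all $t_e\neq0$. By \eqref{eq:coord}, the differentials $dx$ glue. We obtain $\LL$ by gluing trivial local systems on the pants with the signs $\eta_e$. The next lemma is a version of the classical sewing expansion \cite{Fay,Yam}.

\begin{lemma}[Sewing of one-forms]\label{lem:sew}
For each internal flag let $\alpha_f$ be a bounded holomorphic form on $|X_f|<R$. For small $t$ there are unique holomorphic forms $\alpha'_v$ on $P^t_v$, with zero periods, such that
\[
\alpha_f+\alpha'_v=\eta_e(\alpha_{\bar f}+\alpha'_{\bar v})\quad\text{on every neck.}
\]
They are holomorphic in $t$ and vanish at $t=0$. Their Taylor coefficients in $t$ are rational forms with poles only at the internal punctures.
\end{lemma}

\begin{proof}
The form $\alpha'_v$ is recovered from its negative modes by Cauchy integrals against $B_v$ over the circles $|X_f|=R/2$. Let $\tau_f$ be $\alpha_f$ plus the positive-mode part of $\alpha'_v$ at $f$. We have
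\begin{equation}\label{eq:neck}
X_{\bar f}^{d-1}dX_{\bar f}=-t_e^dX_f^{-d-1}dX_f .
\end{equation}
So the neck conditions say exactly that the negative-mode part of $\alpha'_v$ at each $f$ is $\eta_e\tau_{\bar f}$. On $|X_f|=R/2$ this form is $O(|t_e|\,\|\tau\|_\infty)$. Hence the conditions read $\tau=\alpha+\mathcal K_t\tau$, where $\mathcal K_t$ is holomorphic in $t$ and has norm $O(|t|)$. The Neumann series gives existence, uniqueness and holomorphy. By \eqref{eq:neck}, each Taylor coefficient has finitely many negative modes, so it is rational.
\end{proof}

We apply the lemma twice.
\begin{itemize}
\item Fix $z'\in P_v$ outside the discs. Take $\alpha_f=B_v(\cdot,z')$ at the flags of $v$ and $\alpha_f=0$ elsewhere. This produces the $\LL$-valued kernel $B$ with zero periods around all necks. It is symmetric: it is the normalized Bergman kernel of $\Sigma_t$, or the anti-invariant part of the normalized Bergman kernel of the double cover defined by $\LL$.
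\item Take $\alpha_f=\frac{m_v}{r_f}\,d\log(1-z_f)$ and write $\alpha'_v=d\chi_v$. Put $y=y_v+\chi_v$ on $P^t_v$. By \eqref{eq:coord}, $y$ changes across a neck by $y\mapsto\eta_ey+cx+c'$.
\end{itemize}
For small $t$, the data $(\Sigma_t,\LL,dx,y,B)$ form a twisted spectral curve, which we also denote by $\Sigma_t$. Its ramification points and vital points are the $o_v$.

\subsection{The mirror map}
For $r_f\ne0$, let $c_f$ be the constant term of $\chi_v$ in its expansion in $X_f$. The residue theorem for $\chi_v\,dx$ gives $\sum_{f\in v}r_fc_f=0$. If $o_v$ is a ramification point, this plane is spanned by $(1,1,1)$ and $(s_f/r_f)_f$, because $m_v\ne0$. If $o_v$ is vital, the two numbers $c_f$ are equal. We can therefore fix the additive constant in $\chi_v$ and find $\xi_v(t)$ such that
\begin{equation}\label{eq:xi}
c_f=\xi_v\,s_f/r_f,\qquad\text{with }\xi_v=0\text{ if $o_v$ is vital.}
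\end{equation}

\begin{definition}[Mirror map]
We set $\widetilde X_f=e^{\xi_v/r_f}X_f$ and $Q_e=\widetilde X_f\widetilde X_{\bar f}=t_e\exp\big(\xi_v/r_f+\xi_{\bar v}/r_{\bar f}\big)$.
\end{definition}
Since $\xi_v(0)=0$, the map $t\mapsto Q$ is biholomorphic near $0$. Modes of correlators of $\Sigma_t$ are always taken in the coordinates $\widetilde X_f$.

\begin{remark}[Untwisted curves]\label{rem:all}
Suppose that all $\eta_e=1$ and that one can choose $s_{\bar f}=-s_f$. Then $dy$ is a global differential, and $\Sigma_t$ is a spectral curve in the sense of \cite{HMO}.

Conversely, take any such curve for which $dx$ and $dy$ have at most simple poles. Cut it into pants along loops whose classes span the $\mathcal A$-cycles, and read off $r_f$ and $s_f$ from the periods. Assume the open condition that $r_f\ne0$ on the necks and that all $m_v\ne0$. Varying the complex structure with these periods fixed then leads to $\Sigma_t$. The free energies are holomorphic on the complement of a proper analytic subset of Teichm\"uller space. So Theorem~\ref{thm:vertex} determines them by analytic continuation.
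\end{remark}

\section{The vertex formula}\label{sec:vertex}
\subsection{Correlators, free energies and variations}
For a function $\Psi$ of the variables $p_{f,d}$, put
\begin{equation}\label{eq:G}
\cG[\Psi]=\exp\Big(-\sum_e\sum_{d\ge1}\eta_e\,d\,Q_e^d\,\frac{\partial^2}{\partial p_{f,d}\,\partial p_{\bar f,d}}\Big)\Psi\,\Big|_{p_f=0\text{ for internal }f},\qquad \cZ_\Gamma=\cG\Big[\prod_v\cZ_v\Big].
\end{equation}
By \eqref{eq:schur} and the orthogonality of Schur functions,
\begin{equation}\label{eq:statesum}
\cZ_\Gamma=\sum_{(\lambda_f)}\prod_e(-\eta_eQ_e)^{|\lambda_f|}\prod_v\Big(C_{\lambda_f\lambda_{f^+}\lambda_{f^{++}}}(q_v)\prod_{f\in v}q_v^{\varphi_f\kappa(\lambda_f)/2}\Big)\prod_{\text{legs}}\sch_{\lambda_f}(p_f).
\end{equation}
Here $\lambda_{\bar f}=\lambda_f^t$ if $\eta_e=1$, and $\lambda_{\bar f}=\lambda_f$ if $\eta_e=-1$. By Wick's theorem, $\log\cZ_\Gamma$ is a sum over connected graphs, and
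\[
\log\cZ_\Gamma\big|_{p=0}=\sum_{h\ge0}\hbar^{2h-2}\cF_h(Q).
\]

\begin{theorem}[Vertex formula for LogTR]\label{thm:vertex}
For every weighted graph, the following identities hold between convergent power series in $Q$.
\begin{enumerate}
\item[(i)] For legs $f_1,\dots,f_n$ with $r_{f_i}\ne0$ and for $d_i\ge1$, the correlators of $\Sigma_t$ satisfy
\[
\om_{h,n}[f_1d_1,\dots,f_nd_n]=[\hbar^{2h-2+n}]\prod_{i=1}^n\Big(d_i\frac{\partial}{\partial p_{f_i,d_i}}\Big)\log\cZ_\Gamma\,\Big|_{p=0}.
\]
\item[(ii)] For $h\ge2$, the free energies \eqref{eq:F} satisfy $F_h(\Sigma_t)=\sum_vF_h(P_v)+\cF_h(Q)$.
\item[(iii)] For all $h\ge0$ and every edge $e=\{f,\bar f\}$,
\[
Q_e\frac{\partial\cF_h}{\partial Q_e}=\frac{r_f}{4\pi\ii}\oint_{|X_f|=R/2}\frac1{dx(z)}\Big(\om^\circ_{h-1,2}(z,z)+\sum_{h_1+h_2=h}\om^\circ_{h_1,1}(z)\,\om^\circ_{h_2,1}(z)\Big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (iii) are proved in Appendix~\ref{app:corr}, and part (ii) in Appendix~\ref{app:free}.
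\end{proof}

Part (iii) is a variational formula along directions that move the ramification points and the periods of $dx$. It also expresses $\cF_0$ and $\cF_1$ through the spectral curve. We have not compared $\cF_1$ with the closed formula involving the Bergman tau-function.

\begin{remark}
In the setting of Remark~\ref{rem:all}, put $\mathbf v_f=(r_f,s_f)$ and $n_e=\mathbf v_{\bar f^+}\wedge\mathbf v_{f^+}$. Then $m_{\bar v}\mathbf v_{f^+}+m_v\mathbf v_{\bar f^+}=n_e\mathbf v_f$. Hence $\varphi_f/m_v-\varphi_{\bar f}/m_{\bar v}=n_e/(m_vm_{\bar v})$, and \eqref{eq:statesum} becomes \eqref{eq:intro}.
\end{remark}

\subsection{Examples}
\begin{example}\label{ex:chain}
Take $x=\log z$ and $y=\sum_{j=1}^My_j\log(1-z/a_j)$, with $|a_1|\ll\dots\ll|a_M|$. The graph is a chain with one vital leg at each vertex, and $m_j=y_j$. The mirror map is trivial, with $Q_j=-a_j/a_{j+1}$. Each vertex is the Gaussian \eqref{eq:vitalZ}, so
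\begin{equation}\label{eq:chain}
\sum_h\hbar^{2h-2}\cF_h=\sum_{j<l}\sum_{d\ge1}\frac{(a_j/a_l)^d}{d\cdot2\sinh\frac{d\hbar}{2y_j}\cdot2\sinh\frac{d\hbar}{2y_l}}.
\end{equation}
For $h\ge2$ this is the non-constant part of the result of \cite[Example 3.2]{HMO}.
\end{example}

\begin{example}
Take $\PP^1$ with four punctures and generic residues, so that there are two ramification points. The graph has one edge, and
\[
\exp\sum_h\hbar^{2h-2}\cF_h=\sum_\lambda(-Q)^{|\lambda|}\,e^{-\frac{\hbar\,n\,\kappa(\lambda)}{2m_1m_2}}\,\sch_\lambda(q_1^\rho)\,\sch_{\lambda^t}(q_2^\rho).
\]
The complex numbers $m_1,m_2,n$ are independent. Local curves in threefolds correspond to $m_1=m_2=1$ and $n\in\mathbb Z$.
\end{example}

\section{Mirror symmetry in odd dimension}\label{sec:mirror}
\subsection{The mirror curve}
Let $Z$ be a smooth quasi-projective variety of dimension $2k+3$ with an action of a torus $T$. The following assumption is modelled on the locally anti-diagonal actions of \cite{Sch}.

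\begin{assumption}\label{ass}
\begin{itemize}
\item There are finitely many fixed points and finitely many compact irreducible invariant curves $C_e$. Each $C_e$ is a $\PP^1$ joining two fixed points, and its tangent weight is not proportional to any other weight at these points.
\item At each fixed point $v$ the weights are $r_1,r_2,r_3,\pm\epsilon_{v,1},\dots,\pm\epsilon_{v,k}$, with $r_1+r_2+r_3=0$. Every $C_e$ through $v$ is tangent to one of the first three directions.
\end{itemize}
\end{assumption}

We specialize the weights to generic complex numbers. The potentials, defined by localization, are
\[
\GW_h(Z)=\sum_{\beta\ne0}\sQ^\beta\int_{[\overline{\mathcal M}_h(Z,\beta)]^{\rm vir}}1 .
\]
The fixed points, their first three directions and the curves $C_e$ form a trivalent graph $\Gamma$ with weights $r_f$. The potentials are additive over its components, so we assume that it is connected. Choose cyclic orders and put
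\begin{equation}\label{eq:m}
m_v=\Big(\ii^{\,k+1}\prod_{j=1}^k\epsilon_{v,j}\Big)^{-1}.
\end{equation}

For an edge $e=\{f,\bar f\}$, let $(b_0,\dots,b_k)=(r_{f^+},\epsilon_{v,1},\dots,\epsilon_{v,k})$, and define $\bar b_j$ in the same way from $\bar f$. Modulo $\mathbb Zr_f$, the normal weights of $C_e$ at $v$ are $\pm b_0,\dots,\pm b_k$, and they agree with those at $\bar v$. After reordering we therefore have $\bar b_j=\varsigma_jb_j+l_jr_f$, with $\varsigma_j=\pm1$ and $l_j\in\mathbb Z$. Set
\begin{equation}\label{eq:signs}
\eta_e=-\prod_j\varsigma_j,\qquad \delta_e=(-1)^{\sum_jl_j}.
\end{equation}
We call the family $\Sigma_t$ of this weighted graph the \emph{mirror curve} of $Z$.

\begin{theorem}[Remodeling in dimension $2k+3$]\label{thm:mirror}
Under Assumption~\ref{ass} and the mirror map $Q_e(t)=\delta_e\sQ^{[C_e]}$, we have
\[
\GW_h(Z)=F_h(\Sigma_t)-\sum_vF_h(P_v)\qquad\text{for all }h\ge2 .
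\]
For all $h\ge0$ we have $\GW_h(Z)=\cF_h(Q)$. In particular, genus $0$ and genus $1$ are given by Theorem~\ref{thm:vertex}(iii).
\end{theorem}

\begin{proof}
Appendix~\ref{app:loc} shows that $\GW_h(Z)=\cF_h(Q)$. Now apply Theorem~\ref{thm:vertex}.
\end{proof}

\begin{corollary}
All the series $\GW_h(Z)$ converge in one neighbourhood of the large radius point. If $\Gamma$ is a tree and $h\ge2$, then $\GW_h(Z)$ is a rational function of the positions of the punctures on $\PP^1$, composed with the inverse mirror map.
\end{corollary}

\begin{proof}
The correlators of $\Sigma_t$ are holomorphic on a polydisc in $t$ that does not depend on $h$. Theorem~\ref{thm:vertex}(iii) then gives the first claim. For a tree, $\LL$ is trivial and the $s_f$ can be matched across all edges. So $dx$, $dy$ and $B$ are rational. Formula \eqref{eq:F} is a rational expression in their jets, summed over all ramification points.
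\end{proof}

\subsection{Examples}
\begin{example}[The geometry behind arbitrary residues]\label{ex:ZM}
Let $N_M$ be the toric small resolution of $\{\alpha\beta=u_1\cdots u_M\}\subset\C^{M+2}$ whose $j$-th chart has coordinates
\[
\alpha/(u_1\cdots u_{j-1}),\qquad \beta/(u_{j+1}\cdots u_M),\qquad u_l\ \ (l\ne j).
\]
Let $Z_M=N_M\times\C^M$, of dimension $2M+1$. Give $\alpha$ the weight $w$, give $u_j$ the weight $-\epsilon_j$, and give the $j$-th coordinate of $\C^M$ the weight $\epsilon_j$. The compact invariant curves form a chain $C_1,\dots,C_{M-1}$. At the $j$-th fixed point we have the triple
\[
\big(w+\epsilon_1+\dots+\epsilon_{j-1},\ \ \epsilon_j,\ \ -w-\epsilon_1-\dots-\epsilon_j\big)
\]
and the pairs $\pm\epsilon_l$ for $l\ne j$. Formulas \eqref{eq:m} and \eqref{eq:signs} give $\eta_e=1$, $\delta_e=-1$ and $m_j=\epsilon_j/\varpi$, where $\varpi=\ii^M\epsilon_1\cdots\epsilon_M$. The mirror curve is
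\[
x=w\log z+\sum_j\epsilon_j\log(1-z/z_j),\qquad y=-\varpi^{-1}\log z .
\]
On the edge $C_j$ we have $\varphi_f/m_v-\varphi_{\bar f}/m_{\bar v}=-1/m_j$, as in Example~\ref{ex:chain}, so the two state sums coincide. Hence $\sum_h\GW_h(Z_M)$ is the series \eqref{eq:chain}, with $\hbar/y_j=\varpi/\epsilon_j$ and $a_j/a_{j+1}=\sQ^{[C_j]}$. For $M=2$, the manifold $Z_2$ is the resolved conifold times $\C^2$, and we recover the refined conifold.
\end{example}

Our second example has a loop. Let $Z$ be the total space of $\mathcal O(-1)^{\oplus3}$ over $\PP^2$. Take $w_1+w_2+w_3=0$, let $(i,j,l)$ run over the cyclic permutations of $(1,2,3)$, and put $\epsilon_i=w_l-w_j$. Let the $a$-th summand have weight $-2w_a-w_i$ at the $i$-th fixed point. The weights there are
\[
(w_i-w_j,\ w_i-w_l,\ -3w_i)\quad\text{and}\quad\pm\epsilon_i .
\]
We find $m_i=-1/\epsilon_i$, and $\eta_e=\delta_e=-1$ on all three edges. So $\LL$ is non-trivial.

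\begin{theorem}[Mirror of the local $\PP^2$ fivefold]\label{thm:P2}
Let $\sQ$ be the Novikov variable of a line, and put $\theta=2\sQ^{1/3}$. Let $\Sigma$ be the elliptic curve
\[
Y_1+Y_2+Y_3=\theta^2+2/\theta,\qquad Y_1Y_2Y_3=1 .
\]
Let $e_\pm$ be the roots of $Y^2-(\theta^2+4/\theta)Y+4/\theta^2$, and put
\[
G_i=\sqrt{\frac{e_-(e_+-Y_i)}{e_+(e_--Y_i)}},\qquad x=-\sum_iw_i\log Y_i,\qquad y=\frac1{4\epsilon_1\epsilon_2\epsilon_3}\sum_i\epsilon_i\log\frac{G_i-1}{G_i+1}.
\]
The $G_i$ are sections of one non-trivial sign local system $\LL$. Choose their signs so that they are permuted by the order-three lift of the cyclic symmetry. Let $B$ be the unique $\LL$-valued kernel as in Definition~\ref{def:curve}. Then for $h\ge2$,
\[
\GW_h(Z)=F_h(\Sigma)-\lim_{\sQ\to0}F_h(\Sigma).
\]
In particular, $\GW_h(Z)$ is an algebraic function of $\sQ$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:P2}.
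\end{proof}

As a check on the twist, the coefficient of $\sQ$ in \eqref{eq:statesum} at $\hbar=1$ is
\[
-\sum_{i<j}\frac1{4\sinh\frac{\epsilon_i}2\sinh\frac{\epsilon_j}2}=-\frac1{8\prod_i\cosh\frac{\epsilon_i}4}.
\]
The poles cancel, as they must because the moduli spaces are compact. The constant term is the genus-one invariant $-1/8$ of \cite{PZ}.

\section{Conclusion and future directions}
For differentials with simple poles, LogTR is computed by the topological vertex whether or not the residues are integral. The several quantum parameters seen in \cite{HMO} are the numbers $e^{-\hbar/m_v}$, one for each pair of pants. On a Calabi--Yau manifold of dimension $2k+3$, their logarithms are products of the anti-diagonal weights at the fixed points. The following questions remain.
\begin{itemize}
\item \textbf{General torus actions.} The vertex then involves five Hodge classes \cite{GPS}, and a pair of pants accounts for only three. We do not know a spectral curve in this case.
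\item \textbf{Poles of higher order.} The argument of Appendix~\ref{app:corr} is local on the pieces. It should extend once spheres with an irregular puncture are added to the pants.
\item \textbf{Quantum curves.} The monodromy $y\mapsto\pm y+cx+c'$ prevents the mirror of a general fivefold from lying in a torus. It would be interesting to find the operators that quantize it.
\end{itemize}

\appendix

\section{Proof of Theorem~\ref{thm:vertex}: correlators}\label{app:corr}
We show that the recursion and the state sum solve the same problem, and that this problem has at most one solution.

\subsection{Sewn systems}
A \emph{sewn system} is a family of symmetric forms $\oh_{h,n}$ on the disjoint union of the $P_v$. The forms are formal power series in $Q$ and have the following properties.
\begin{enumerate}
\item[(S0)] At $Q=0$ they are the $\om^v_{h,n}$, extended by zero to points on different pants. The coefficient of every non-constant monomial is rational. In each variable it has no residues, and its poles are only at the $o_v$ and at the internal punctures.
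\item[(S1)] The loop equations \eqref{eq:loop} hold coefficientwise at each ramification point $o_v$. At a vital point, the coefficients of non-constant monomials are regular.
\item[(S2)] In each variable the modes satisfy $\oh_{f,-d}=-\eta_eQ_e^d\,\oh_{\bar f,d}$, for all internal flags $f$ and all $d\ge1$.
\end{enumerate}

\begin{lemma}\label{lem:unique}
There is at most one sewn system.
\end{lemma}

\begin{proof}
We use induction on the total degree $N$ in $Q$ and then on $2h-2+n\ge-1$. Degree $0$ is fixed by (S0). Let $\Delta(z)$ be the difference of the degree-$N$ parts of $\oh_{h,n}(z,I)$ in two sewn systems, for generic $I$ and $z\in P_v$.

By (S2), the negative modes in degree $N$ are determined by lower degrees. So $\Delta$ is regular at the internal punctures. By (S1) it is regular at a vital point.

Let $o_v$ be a ramification point. By induction, the only terms of the second expression in \eqref{eq:loop} that can differ in degree $N$ are the products of $\oh_{h,n}$ in degree $N$ with $\oh_{0,1}$ in degree $0$. Hence both
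\[
\frac{\Delta(z)+\Delta(\sigma z)}{dx}\qquad\text{and}\qquad\frac{y_v(\sigma z)\Delta(z)+y_v(z)\Delta(\sigma z)}{dx}
\]
are holomorphic. So is $\big(y_v(\sigma z)-y_v(z)\big)\Delta(z)/dx$. Both $y_v(\sigma z)-y_v(z)$ and $dx$ have a simple zero at $o_v$, so $\Delta$ is regular there. Thus $\Delta$ is a holomorphic form on $\PP^1$, and it vanishes.
\end{proof}

\subsection{The recursion gives a sewn system}
The points $o_v$ and the involutions $\sigma$ do not depend on $t$. By Lemma~\ref{lem:sew}, $y$ and $B$ are holomorphic in $t$ on the pants, including at $t=0$. By \eqref{eq:TR}, each stable $\om_{h,n}$ is a polynomial in derivatives of $B(z_i,\cdot)$ at the $o_v$, with coefficients holomorphic in $t$. Its Taylor coefficients in $t$ are therefore rational and residue-free, with poles only at the $o_v$ and at the internal punctures. They satisfy (S1), because the principal parts at the vital points do not depend on $t$.

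Now translate $x$ by $\xi_v$ on each $P_v$. That is, in each variable define
\begin{equation}\label{eq:flow}
\oh_{h,n}=\sum_{j\ge0}\frac{(-\xi_v)^j}{j!}\Big(d\circ\frac1{dx}\Big)^j\om_{h,n},
\end{equation}
and express $t$ through $Q$. Away from $o_v$, this is the push-forward by the time-$\xi_v$ flow of the vector field $\partial_x$. The modes of $\oh$ in $X_f$ are the modes of $\om$ in $\widetilde X_f$. The forms $\om^\circ$ match on the necks up to $\eta_e$, so \eqref{eq:neck} with $Q_e$ in place of $t_e$ gives (S2).

The operator in \eqref{eq:flow} preserves rationality and the absence of residues, and it creates poles only at ramification points. It preserves $dx\,dx'/(x-x')^2$, so it creates no pole on the diagonal. It replaces the functions \eqref{eq:loop}, which are holomorphic functions of $x$, by their translates. So (S1) is preserved.

It remains to check (S0) for $\oh_{0,1}$. The non-constant coefficients are rational because $\partial_xy_v$ is rational. The translation lowers the constant term of $y$ at $f$ by $\xi_vs_f/r_f$, which equals $c_f$ by \eqref{eq:xi}. So $\oh_{0,1}-\om^v_{0,1}$ has no residue at the internal punctures and is regular at the legs. By the residue theorem it has no residue at $o_v$ either. Hence \eqref{eq:flow} is a sewn system.

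\subsection{The state sum gives a sewn system}
Set the leg variables to zero. Let $\gamma$ be the linear form $\alpha\mapsto\sum\alpha_{f,d}\,p_{f,d}/d$, summed over the internal flags of $v$ and over $d\ge1$. For $z_1,\dots,z_n\in P_v$ put
\begin{gather*}
W^v_n(z_1,\dots,z_n)=\sum_{h,j\ge0}\frac{\hbar^{2h-2+n+j}}{j!}\,\om^v_{h,n+j}(z_1,\dots,z_n,\gamma^{\otimes j}),\\
J(z_1)\cdots J(z_n)\,\cZ_v=\cZ_v\sum_{\pi}\prod_{I\in\pi}W^v_{|I|}(z_I),
\end{gather*}
where $\pi$ runs over set partitions. For points on arbitrary pants, let each $J(z)$ act on the factor of its own pants, and set
\[
\langle J(z_1)\cdots J(z_n)\rangle=\cZ_\Gamma^{-1}\,\cG\Big[J(z_1)\cdots J(z_n)\prod_v\cZ_v\Big].
\]
By Wick's theorem, the connected part of this correlator is a sum over connected graphs, with finitely many graphs for each monomial in $Q$ and each power of $\hbar$. It has the form $\sum_h\hbar^{2h-2+n}\oh_{h,n}$, where $h$ is the sum of the genera of the vertices plus the first Betti number of the graph.

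\emph{Property (S0).} In a graph with at least one edge, each $z_i$ lies on a vertex that also carries a $\gamma$. That vertex is a stable correlator of $P_v$, or it is $B_v(z_i,\gamma)$. The latter is a rational form with polar parts $\sum_dp_{f,d}X_f^{-d-1}dX_f$. This gives (S0).

\emph{Property (S1).} On a vital pair of pants only $B_v(z_i,\gamma)$ occurs in such graphs, and it is regular at $o_v$. At a ramification point, apply $\gamma$ to the spectator variables in \eqref{eq:loop} and sum. For every product $\mathcal O$ of further insertions, this shows that
\[
\big(J(z)+J(\sigma z)\big)\mathcal O\,\cZ_v/dx\qquad\text{and}\qquad J(z)J(\sigma z)\,\mathcal O\,\cZ_v/dx^2
\]
are holomorphic at $o_v$. Since $\cG$ is linear, the same holds for the correlators $\langle\cdots\rangle$. Taking connected parts, by induction on the number of insertions in $\mathcal O$, gives \eqref{eq:loop}.

\emph{Property (S2).} Near an internal puncture, after removing the linear part of $y_v$, the insertion $J(z)$ acts as the operator
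\begin{equation}\label{eq:J}
J^\circ=\sum_{d\ge1}\Big(p_{f,d}\,X_f^{-d-1}+d\,X_f^{d-1}\frac{\partial}{\partial p_{f,d}}\Big)dX_f .
\end{equation}
This follows from \eqref{eq:Zv} and the polar part of $B_v(z,\gamma)$. From \eqref{eq:G} we have
\[
\cG[p_{f,d}\Psi]=-\eta_eQ_e^d\,\cG\big[d\,\partial\Psi/\partial p_{\bar f,d}\big].
\]
This is (S2) for the full correlators, hence also for their connected parts.

\subsection{End of the proof}
By Lemma~\ref{lem:unique} the two systems coincide. Taking the $d$-th mode of an insertion at a leg $f$ amounts to applying $d\,\partial/\partial p_{f,d}$ at $p_f=0$. This proves (i).

For (iii), note that $Q_e\partial_{Q_e}\cG[\Psi]=\cG\big[\sum_dd\,p_{f,d}\,\partial\Psi/\partial p_{f,d}\big]$. By \eqref{eq:J} and $dx=r_f\,dX_f/X_f$,
\[
\sum_{d\ge1}d\,p_{f,d}\frac{\partial}{\partial p_{f,d}}=\frac{r_f}{4\pi\ii}\oint\frac{:\!J^\circ(z)J^\circ(z)\!:}{dx(z)},
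\]
where the colons place derivatives on the right. This reordering subtracts exactly $dX_fdX'_f/(X_f-X_f')^2$ from $J^\circ(z)J^\circ(z')$. Taking the expectation and the coefficient of $\hbar^{2h-2}$ gives (iii). The right-hand sides of (iii) are holomorphic in $Q$, so $\cF_h$ converges. \qed

\section{Proof of Theorem~\ref{thm:vertex}: free energies}\label{app:free}
Fix $h\ge2$ and let $\oh$ be the sewn system. All computations are coefficientwise in $Q$. On $P_v$ put $\Delta_j=\oh_{j,1}-\om^v_{j,1}$, and let $\Xi_v$ be a rational primitive of $\Delta_0$. Define
\[
(\alpha,\alpha')_v=\sum_{f}\sum_{d\ge1}\frac{\alpha_{f,d}\,\alpha'_{f,-d}}d,\qquad A_f=\sum_{d\ne0}\frac{(\oh_{0,1})_{f,d}\,(\oh_{h,1})_{f,-d}}d .
\]
Here and below, $f$ runs over the internal flags of $v$. By (S2),
\[
A_f=-\eta_e\sum_{d\ge1}\frac{Q_e^d}d\Big((\oh_{0,1})_{f,d}(\oh_{h,1})_{\bar f,d}-(\oh_{0,1})_{\bar f,d}(\oh_{h,1})_{f,d}\Big)=-A_{\bar f}.
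\]
The residue theorem on $P_v$ gives
\begin{equation}\label{eq:resthm}
\Res_{o_v}\Xi_v\,\oh_{h,1}=(\om^v_{0,1},\oh_{h,1})_v-\sum_fA_f .
\end{equation}

Let $\mathcal R_v$ be the contribution of $o_v$ to the right-hand side of \eqref{eq:F} for $\Sigma_t$, minus its value $(2-2h)F_h(P_v)$ at $t=0$. Let
\[
\mathcal L_v=[\hbar^{2h-2}]\ \cZ_\Gamma^{-1}\,\cG\Big[(-\hbar\partial_\hbar\cZ_v)\prod_{u\ne v}\cZ_u\Big],\qquad\text{so that}\quad\sum_v\mathcal L_v=(2-2h)\cF_h .
\]
We prove that
\begin{equation}\label{eq:claim}
\mathcal R_v=\mathcal L_v-\sum_fA_f .
\end{equation}
Summing over $v$ then gives (ii), because $A_f+A_{\bar f}=0$. By \eqref{eq:J}, the expectation of $p_{f,d}$ is $\sum_j\hbar^{2j-1}(\oh_{j,1})_{f,-d}$.

\subsection{Ramification points}
Let $\Phi_v$ be a primitive of $\om^v_{0,1}$ near $o_v$. The contribution to \eqref{eq:F} is an integral over a fixed circle around $o_v$, so the flow \eqref{eq:flow} does not change it. Therefore
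\[
\mathcal R_v=\Res_{o_v}\Phi_v\Delta_h+\Res_{o_v}\Xi_v\,\oh_{h,1}.
\]
Apply \eqref{eq:dil} to each term of \eqref{eq:Zv}. The term $(h,n)=(0,1)$ is treated separately, using $\Res_{o_v}\Phi_vB_v(\cdot,\gamma)=0$. We obtain
\[
-\hbar\partial_\hbar\log\cZ_v=\frac1\hbar\,\om^{v,\circ}_{0,1}(\gamma)+\frac1\hbar\Res_{o_v}\Phi_v\big(W_1^v-W^v_1|_{p=0}\big).
\]
Hence $\mathcal L_v=(\om^v_{0,1},\oh_{h,1})_v+\Res_{o_v}\Phi_v\Delta_h$. Together with \eqref{eq:resthm}, this is \eqref{eq:claim}.

\subsection{Vital points}
Write $a=o_v$ and $u=x-x(a)$. All the $\Delta_j$ are regular at $a$. Since
\[
\log\cZ_v=\sum_j\hbar^{2j-1}\om^{v,\circ}_{j,1}(\gamma)+\tfrac12B_v^\circ(\gamma,\gamma),
\]
we have $\mathcal L_v=\sum_{j=0}^h(1-2j)(\om^v_{j,1},\oh_{h-j,1})_v$.

For $j\ge1$, the form $\om^v_{j,1}$ has its only pole at $a$, with principal part a constant times $u^{-2j}du$. The residue theorem and an integration by parts give
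\[
(\om^v_{j,1},\oh_{h-j,1})_v=\Res_a\Big(\int_a\Delta_{h-j}\Big)\om^v_{j,1}=\frac1{2j-1}\Res_a\frac{u\,\om^v_{j,1}\Delta_{h-j}}{dx}.
\]
Thus
\begin{equation}\label{eq:Lvital}
\mathcal L_v=(\om^v_{0,1},\oh_{h,1})_v-\sum_{j=1}^h\Res_a\frac{u\,\om^v_{j,1}\Delta_{h-j}}{dx}.
\end{equation}

In \eqref{eq:F}, the form $u\,dy$ is regular at $a$, and $dy=dy_v+d(\Delta_0/dx)$. Products of two $\Delta$'s have no residue. So
\[
\mathcal R_v=-\sum_{j=1}^{h-1}\Res_a\frac{u\,\om^v_{j,1}\Delta_{h-j}}{dx}+\Res_a\,u\,d\Big(\frac{\Delta_0}{dx}\Big)\int\om^v_{h,1}.
\]
Integrating by parts twice, the last term becomes
\[
-\Res_a\frac{u\,\om^v_{h,1}\Delta_0}{dx}+\Res_a\Xi_v\,\oh_{h,1}.
\]
With \eqref{eq:resthm} and \eqref{eq:Lvital}, this is \eqref{eq:claim}. \qed

\section{Proof of Theorem~\ref{thm:mirror}}\label{app:loc}
\subsection{Two sums over graphs}
By virtual localization \cite{GP,LS}, $\GW_h(Z)$ is a sum over connected graphs mapping to $\Gamma$. Their vertices carry genera and their edges carry degrees, and each graph is weighted by $1/|\mathrm{Aut}|$.

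A vertex of genus $h'$ and valence $n$ over $v$ contributes
\[
e(T_vZ)^{n-1}\int_{\overline{\mathcal M}_{h',n}}\frac{\prod_w\Lambda(w)}{\prod_i(r_{f_i}/d_i-\psi_i)},
\]
where $w$ runs over the weights at $v$. Put $\vartheta_v=1/m_v$, so that $\prod_j(-\epsilon_{v,j}^2)=-\vartheta_v^2$. By Mumford's relation, the vertex contributes $(-\vartheta_v^2)^{h'-1+n}H_{h',n}$.

Let the normal bundle of $C_e$ split into line bundles of degrees $n_i$, with weights $\alpha_i$ at $v$ and $\bar\alpha_i=\alpha_i-n_ir_f$ at $\bar v$. There are $2k+2$ summands, and $\sum_in_i=-2$. An edge of degree $d$ contributes $\sQ^{d[C_e]}E_d$, where, with $u=r_f/d$,
\begin{equation}\label{eq:E}
E_d=\frac{(-1)^d}{d\,(d!)^2u^{2d}}\prod_iu^{-dn_i-1}\frac{\Gamma(\bar\alpha_i/u)}{\Gamma(1+\alpha_i/u)} .
\end{equation}

By Wick's theorem and \eqref{eq:hodge}, $\cF_h$ is a sum over the same graphs. A vertex contributes
\[
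(-\vartheta_v^2)^{h'-1}H_{h',n}\prod_i\frac{\vartheta_vD_{f_i}(d_i)}{d_ir_{f_i}},
\]
and an edge contributes $-\eta_e\,d\,Q_e^d$. In both sums, move the factors attached to flags onto the edges. Since $r_{\bar f}=-r_f$, the two sums agree provided that
\begin{equation}\label{eq:need}
E_d=\eta_e\,\delta_e^d\,\frac{D_f(d)D_{\bar f}(d)}{d\,r_f^2\,\vartheta_v\vartheta_{\bar v}}.
\end{equation}

\subsection{The edge factor}
Put
\[
S=\prod_{j=0}^k\sin\frac{\pi b_j}u,\qquad \bar S=\prod_{j=0}^k\sin\frac{\pi\bar b_j}{-u}.
\]
These are non-zero by Assumption~\ref{ass}. The numbers $\alpha_i/u$ are $b_0/u$, $-d-b_0/u$ and $\pm b_j/u$ for $j\ge1$. Euler's reflection formula gives
\[
\prod_i\frac1{\Gamma(1+\alpha_i/u)}=\frac{(-1)^d(d-1)!\,D_f(d)\,S\,u^k}{\pi^{k+1}\prod_j\epsilon_{v,j}} .
\]
The same formula holds at $\bar v$, with $u$ replaced by $-u$. Moreover,
\[
\prod_i\Gamma(\bar\alpha_i/u)=\frac{\pi^{2k+2}}{\prod_i\sin(\pi\bar\alpha_i/u)}\prod_i\frac1{\Gamma(1-\bar\alpha_i/u)},\qquad\prod_i\sin\frac{\pi\bar\alpha_i}u=(-1)^{d+k+1}\bar S^2 .
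\]
Insert these into \eqref{eq:E}, and use $\vartheta_v\vartheta_{\bar v}=(-1)^{k+1}\prod_j\epsilon_{v,j}\epsilon_{\bar v,j}$. We find
\[
E_d=(-1)^k\,\frac S{\bar S}\;\frac{D_f(d)D_{\bar f}(d)}{d\,r_f^2\,\vartheta_v\vartheta_{\bar v}} .
\]
Finally, $\bar b_j/u=\varsigma_jb_j/u+l_jd$. Hence $S/\bar S=(-1)^{k+1}\delta_e^d\prod_j\varsigma_j=(-1)^k\eta_e\delta_e^d$. This proves \eqref{eq:need}. \qed

\section{Proof of Theorem~\ref{thm:P2}}\label{app:P2}
We identify the curve of the theorem with $\Sigma_t$, and then compute the mirror map. Put $K=\theta^2+2/\theta$ and $\mathsf e=\epsilon_1\epsilon_2\epsilon_3$. By analyticity we may take the $w_i$ real.

\subsection{The curve}
For large $K$, the cubic splits into three pants. The $i$-th one is close to the line $Y_j+Y_l=K$, with $(U_f)=(Y_j,Y_l,-K)$. Its leg is the puncture $\mathsf p_i$, where $Y_j=1/z$, $Y_l\sim-1/z$ and $Y_i\sim-z^2$. The residues of $dx$ on this pair of pants are $(-\epsilon_l,\epsilon_j,-3w_i)$, as required.

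Plumbing parameters are local coordinates at the degenerate point of $\overline{\mathcal M}_{1,3}$. So $(\Sigma,dx)$ is $(\Sigma_t,dx)$ for some small $t$, and the coordinates \eqref{eq:coord} give
\begin{equation}\label{eq:tasym}
t_e\sim(Y_j/K)(-Y_i/K)\sim-K^{-3}\sim-\sQ .
\end{equation}

The map $Y_i$ has degree two. Its branch values are $0$ and the roots $\theta^2,e_+,e_-$ of $Y(Y-K)^2=4$. So $G_i$ defines a non-trivial sign local system. The two necks adjacent to the $i$-th pair of pants lie over circles in the $Y_i$-plane that enclose neither $e_+$ nor $e_-$. Hence this local system is trivial on the necks. There is only one such non-trivial system, so it is the system $\LL$ obtained by gluing with $\eta_e=-1$.

Normalize $G_i(\mathsf p_i)=1$ in the trivialization on the $i$-th pair of pants, which is the choice made in the theorem up to an overall sign. Put $y_i=\frac12\log\frac{G_i-1}{G_i+1}$. Then $\operatorname{Re}y_i$ is a section of $\LL$, and $dy_i$ has a single pole, at $\mathsf p_i$, with residue $1$.

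For an $\LL$-valued form, $s_{\bar f}=s_f$ on each edge. Since the triangle is an odd cycle, the residue theorem determines the neck periods from the residues at the legs. For $y=\frac1{2\mathsf e}\sum_i\epsilon_iy_i$, the solution on the $i$-th pair of pants is
\[
(s_f)=\frac1{2\mathsf e}(\epsilon_l,\epsilon_j,\epsilon_i).
\]
This gives $m_i=-1/\epsilon_i$. By the uniqueness in Lemma~\ref{lem:sew}, $y$ is the function constructed in Section~\ref{sec:graphs}. An elliptic curve has no non-zero holomorphic $\LL$-valued form, so $B$ is unique.

\subsection{The mirror map}
Let $I_f$ be the average of $\operatorname{Re}(r_fy-s_fx)$ over a circle $|X_f|=\mathrm{const}$. For $y_v$ and the function $x$ of $P_v$, this average vanishes. By \eqref{eq:xi} there are therefore real numbers $A_i,A_i'$ such that, on the $i$-th pair of pants,
\[
I_f=r_fA'_i-s_fA_i,\qquad r_f\log|\widetilde X_f|=\operatorname{Re}x-A_i .
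\]
On the edge from $i$ to $j$ it follows that
\[
\log|Q_e|=\frac{A_j-A_i}{w_i-w_j},\qquad I_{\bar f}=I_f .
\]

Let $\mathsf a=\lim(\operatorname{Re}y_i-\log|z|)$ at $\mathsf p_i$. By the $S_3$ symmetry, the six values $\operatorname{Re}y_j(\mathsf p_i)$ with $j\ne i$ are equal to one number $\mathsf b$. At the leg $\mathsf p_i$ we obtain
\[
I_f=-\frac{3w_i\epsilon_i}{2\mathsf e}(\mathsf a-\mathsf b).
\]

These six linear equations determine the $A_i$ and $A_i'$. Indeed, the $I_f$ sum to zero at each vertex. In the homogeneous system this forces all $I_f$ on the triangle to vanish, and then $A_i=A_i'=0$ because $m_i\neq0$. Substitution shows that the solution is
\[
A_i=-w_iL,\qquad A_i'=\frac{\epsilon_iL}{2\mathsf e},\qquad L=\tfrac32(\mathsf a-\mathsf b).
\]
So $\log|Q_e|=L$ on all three edges.

Put $D^2=\theta^2+8/\theta$. Then $e_+e_-=4/\theta^2$, and for suitable square roots $\sqrt{e_+}-\sqrt{e_-}=\theta$ and $\sqrt{e_+}+\sqrt{e_-}=D$. Evaluating $y_i$ at $Y_i=0$ and at $Y_i=\infty$ gives
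\[
\mathsf a=\tfrac12\log\big|\theta^3D/16\big|,\qquad \mathsf b=\pm\tfrac12\log|D/\theta| .
\]
The lower sign would give $L\sim\frac34\log|\theta|$, which contradicts \eqref{eq:tasym}. So $L=3\log|\theta/2|=\log|\sQ|$.

The holomorphic function $Q_e/\sQ$ thus has modulus one, and by \eqref{eq:tasym} it equals $-1=\delta_e$. Theorem~\ref{thm:mirror} now gives the formula for $\GW_h(Z)$. The data $dx$, $dy$ and $B$ are algebraic in $\theta$, and so is $F_h$. \qed

\end{document}
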